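\documentclass{siamart220329}
\usepackage{amsfonts,amssymb,mathtools,algpseudocode}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{Structured Multilevel Sampling for Faster Approximate DNF Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a formula in disjunctive normal form (DNF) with $m$ terms and $L$ literal occurrences. The 1989 algorithm of Karp, Luby, and Madras approximates its number of satisfying assignments to relative error $\eps$ using $O(m/\eps^2)$ term evaluations. This bound is optimal when the terms are black boxes, and no polynomial improvement has been known for general explicit formulas. This work gives a randomized algorithm that runs in time $\Ot(L+m/\eps+1/\eps^2)$, with no restriction on the width of the terms or the number of variables. The algorithm samples from nested affine subspaces and records each term either pointwise or through its Fourier transform, whichever is sparser. It also maintains the size of a union of affine subspaces under insertions and deletions, with update time proportional to $1/\eps$. For arbitrary product distributions and additive error, a recursive multilevel estimator gives a polynomial saving over independent sampling when the number of variables is subpolynomial in $m$ and $1/\eps$.
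\end{abstract}

\section{Introduction}

Computing the probability that at least one of many overlapping events occurs is a basic task in network reliability \cite{karger,kl}, in probabilistic databases \cite{dalvi}, and in the processing of data streams \cite{pavan}. Its standard form is DNF counting: given a disjunction of $m$ terms over $n$ Boolean variables, find the number of satisfying assignments. The exact problem is \#P-complete \cite{valiant}, and it was one of the first such problems to receive a fully polynomial randomized approximation scheme. We study the running time of such schemes.

Karp and Luby (1983) gave the first scheme \cite{kl}. Karp, Luby, and Madras (1989) reduced its cost to $O(m/\eps^2)$ term evaluations, and hence to time $O(mn/\eps^2)$, for relative error $\eps$ \cite{klm}. Several other methods have followed. Chakraborty, Meel, and Vardi (2016) obtained a scheme from random parity constraints \cite{cmv}, and Meel, Shrotri, and Vardi (2017) brought its time to within logarithmic factors of $mn/\eps^2$ \cite{msv}. Streaming algorithms process the terms one at a time, with a time bound per term that is proportional to $1/\eps^2$ \cite{mvc,pavan}. The deterministic algorithm of Gopalan, Meka, and Reingold (2013) takes superpolynomial time \cite{gmr}. To our knowledge, no worst-case bound for general formulas has improved on the product $m/\eps^2$ by a polynomial factor, even if polynomial factors in $n$ are ignored.

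Bringmann et al.\ (2025) identified a reason for this \cite{blnrw}. They proved that $\Omega(m/\eps^2)$ queries are necessary to estimate the size of a union of $m$ sets if each set can only be measured, sampled, and tested for membership. They also showed that geometry helps: the volume of a union of $m$ boxes in dimension $d$ can be approximated in time $(m+1/\eps^2)\log^{O(d)}m$. A term is a box in dimension $n$, so this bound is exponential in $n$ for DNF counting. The question remains whether the Karp--Luby--Madras bound can be beaten for the problem it was designed for.

We answer this question affirmatively. The estimator still rests on about $1/\eps^2$ sample points, but it does not compare each point with each term. As in earlier hashing algorithms, the sample is an affine subspace over $\F$, so every term meets it in an affine subspace. We hash the sample linearly into a table with $O(1/\eps^2)$ cells. The image of a term then either occupies $O(1/\eps)$ cells or has $O(1/\eps)$ nonzero Fourier coefficients. Terms of the second kind are accumulated in the Fourier domain, where one transform serves all of them.

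Several ingredients are standard. Counting through nested random subspaces goes back to Stockmeyer (1983) \cite{stockmeyer}, and our choice of level follows distinct-element algorithms \cite{bjkst,gibbons}. Reading isolated items from bit counters is a group-testing device \cite{cormode}, and hashing before a Fourier transform is used in sparse convolution \cite{bfn,cole}. The duality between a subspace and its annihilator underlies the MacWilliams identities \cite{macwilliams}. What differs from \cite{cmv,msv,pavan} is the evaluation of the sample. Their algorithms may list $1/\eps^2$ points for a single term, whereas ours changes only $O(1/\eps)$ entries of each table.

We obtain three results. First, the size of a union of affine subspaces of $\F^D$ can be maintained under insertions and deletions in time $1/\eps$ per update and $1/\eps^2$ per query, up to factors polynomial in $D$ and $\log(m/\eps)$ (Theorem~\ref{thm:affine}). Second, a telescoping decomposition reduces any DNF formula to polylogarithmically many such unions in polylogarithmic dimension. This yields the main result, an approximation scheme with running time
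\[
 \Ot\bigl(L+m/\eps+1/\eps^2\bigr),
\]
where $L$ is the length of the formula (Theorem~\ref{thm:main}). Apart from reading the input, it saves a factor $\min\{m,1/\eps\}$ over $m/\eps^2$, up to logarithms. Third, for variables with arbitrary probabilities we give an additive approximation in time $\Ot(n^{O(1)}(m/\eps^{1.39}+m^{0.38}/\eps^{2.01}))$ (Theorem~\ref{thm:weighted}).

Section~\ref{sec:setup} fixes notation and introduces the estimator. Section~\ref{sec:affine} analyzes it for unions of affine subspaces. Section~\ref{sec:dnf} treats general formulas, and Section~\ref{sec:weighted} treats product distributions. Section~\ref{sec:conclusion} lists what remains open. Propositions are proved where they are stated, and the other proofs appear in the appendices.

\section{Structured Sampling for DNF Counting}\label{sec:setup}

Subsection~\ref{sub:notation} defines the problem, and Subsection~\ref{sub:nested} describes the hierarchy of samples.

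\subsection{Problem and Notation}\label{sub:notation}

Write $[k]=\{1,\dots,k\}$. A formula $F$ has terms $T_1,\dots,T_m$. Each term is a nonempty set of literals containing no complementary pair, and $C_i\subseteq\{0,1\}^n$ is the subcube of assignments that satisfy $T_i$. The length of $F$ is $L=\sum_i|T_i|$. We assume that every variable occurs, so that $m,n\le L$. For $S\subseteq[m]$, define
\[
 \mu(S)=2^{-n}\Bigl|\bigcup_{i\in S}C_i\Bigr|,\qquad \mu=\mu([m]).
\]
Given $0<\eps\le1/2$, the task is to compute $\widehat\mu$ with $|\widehat\mu-\mu|\le\eps\mu$.

Running times are worst-case times on a random access machine with fair coins and words of $O(\log(L/\eps))$ bits. The output is an integer multiplied by a power of two. The notation $\Ot$ hides a fixed power of $\log(L/\eps)$.

\subsection{Nested Affine Samples}\label{sub:nested}

A subcube is an affine subspace of $\F^n$. Consider, more generally, affine subspaces $A_1,\dots,A_m$ of $\F^D$, and let $U=\bigcup_iA_i$. A subspace may be empty, and it may be given by equations or by a point and a basis.

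Draw $H\in\F^{D\times D}$ and $b\in\F^D$ uniformly and independently. For $0\le\ell\le D$, let $W_\ell$ be the set of $x$ for which the first $\ell$ coordinates of $Hx+b$ vanish. Then $\F^D=W_0\supseteq\dots\supseteq W_D$. The \emph{coverage function} and the \emph{sample count} at level $\ell$ are
\[
 c_\ell(x)=\sum_{i=1}^m\mathbf 1\{x\in A_i\cap W_\ell\},
 \qquad Z_\ell=|\spt c_\ell|=|U\cap W_\ell|.
\]
Each $2^\ell Z_\ell$ is an unbiased estimator of $|U|$. We will use a level at which $Z_\ell$ is of order $1/\eps^2$. At such a level, each of the $m$ sets $A_i\cap W_\ell$ can itself have order $1/\eps^2$ points. We must therefore find $Z_\ell$ without listing these sets.

\section{Analysis for Unions of Affine Subspaces}\label{sec:affine}

Subsection~\ref{sub:variance} bounds the sampling error, Subsection~\ref{sub:evaluate} computes the sample counts, and Subsection~\ref{sub:cost} states the resulting cost. Throughout the section,
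\[
 K=\lceil 80/\eps^2\rceil,\qquad r=\lceil\log_2(2K)\rceil,\qquad \rho=\lceil\log_2(10K)\rceil .
\]

\subsection{Variance}\label{sub:variance}

Let $\ell^*$ be the least $\ell\ge0$ with $2^{-\ell}|U|\le K/2$. Clearly $\ell^*\le D$.

\begin{proposition}\label{prop:variance}
With probability at least $9/10$, we have $Z_{\ell^*}\le K$ and
\[
 \bigl|2^\ell Z_\ell-|U|\bigr|\le\eps|U|\qquad\text{for all }\ell\le\ell^*.
\]
\end{proposition}

\begin{proof}
The case $\ell^*=0$ is immediate because $Z_0=|U|$. Suppose that $\ell^*\ge1$. For $x\ne x'$, the vectors $Hx+b$ and $Hx'+b$ are independent and uniform. Hence $\operatorname{Var}Z_\ell\le\E Z_\ell=2^{-\ell}|U|$. By Chebyshev's inequality and the minimality of $\ell^*$, the displayed bound fails with probability at most
\[
 \sum_{\ell\le\ell^*}\frac{2^\ell}{\eps^2|U|}
 \le\frac{2^{\ell^*+1}}{\eps^2|U|}\le\frac{8}{\eps^2K}\le\frac1{10}.
\]
When it holds, $Z_{\ell^*}\le(1+\eps)K/2\le K$.
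\end{proof}

\subsection{Evaluation of the Sample}\label{sub:evaluate}

We store a table $f:\F^r\to\mathbb Z$ as two integer arrays $P$ and $P'$, with the meaning
\begin{equation}\label{eq:arrays}
 f(y)=P(y)+2^{-r}\sum_{\xi\in\F^r}P'(\xi)(-1)^{\xi\cdot y}.
\end{equation}
The next proposition is the source of the speedup.

\begin{proposition}\label{prop:arrays}
Let $S\subseteq\F^r$ be a nonempty affine subspace and let $a\in\mathbb Z$. One can add $a\mathbf 1_S$ to $f$ by changing at most $2^{r/2}$ array entries, using $2^{r/2}r^{O(1)}$ operations. All values of $f$ can be computed with $O(r2^r)$ arithmetic operations.
\end{proposition}

\begin{proof}
Write $S=s+V$ with $\dim V=k$. If $k\le r/2$, add $a$ to $P(y)$ for the $2^k$ points $y\in S$. Otherwise, use the identity
\[
 \sum_{\xi\in V^\perp}(-1)^{\xi\cdot(y+s)}=2^{r-k}\mathbf 1_S(y),
\]
and add $a2^k(-1)^{\xi\cdot s}$ to $P'(\xi)$ for the $2^{r-k}$ vectors $\xi\in V^\perp$. A basis of $V^\perp$ is found by Gaussian elimination. One fast Walsh--Hadamard transform evaluates \eqref{eq:arrays} at every $y$.
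\end{proof}

The domain of $c_\ell$ is too large for such a table, but its support is small at level $\ell^*$. Draw independent uniform matrices $G_1,\dots,G_\rho\in\F^{r\times D}$. For a function $c:\F^D\to\{0,\dots,m\}$, define the tables
\begin{equation}\label{eq:tables}
 f_{g,0}(y)=\sum_{x:\,G_gx=y}c(x),\qquad
 f_{g,j}(y)=\sum_{x:\,G_gx=y,\ x_j=1}c(x),
 \qquad g\in[\rho],\ j\in[D].
\end{equation}
The following lemma is proved in Appendix~\ref{app:recover}.

\begin{lemma}\label{lem:recover}
There is a procedure that reads the tables \eqref{eq:tables} and, in time $K(D+\log(mK))^{O(1)}$, either returns $|\spt c|$ or reports failure. It never returns a wrong value. For every fixed $c$ with $|\spt c|\le K$, it reports failure with probability at most $1/10$.
\end{lemma}

\subsection{Computational Complexity}\label{sub:cost}

We keep the tables \eqref{eq:tables} of every $c_\ell$ in the form \eqref{eq:arrays}. A query returns $2^\ell Z_\ell$ for the least $\ell$ at which the procedure of Lemma~\ref{lem:recover} succeeds.

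\begin{theorem}\label{thm:affine}
A multiset of at most $m$ affine subspaces of $\F^D$ can be maintained with the following costs, where $\Pi=(D+\log(m/\eps))^{O(1)}$:
\begin{itemize}
\item inserting a subspace, or deleting one that is present, takes time $\Pi/\eps$;
\item initialization and each query take time $\Pi/\eps^2$, and the space is $\Pi/\eps^2$.
\end{itemize}
For every fixed sequence of operations, each query returns the size of the current union to relative error $\eps$ with probability at least $4/5$. In particular, the union of $m$ given subspaces can be estimated in time $\Pi(m/\eps+1/\eps^2)$.
\end{theorem}

The proof appears in Appendix~\ref{app:affine}. Taking $D=n$ already improves on $m/\eps^2$ when $n$ is small, and it gives a streaming algorithm for DNF counting that allows deletions. The polynomial factor in $n$ is removed next.

\section{Formulas with Many Variables}\label{sec:dnf}

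Two terms overlap appreciably only if they differ in few literals. A family of mutually similar terms, in turn, can be represented in low dimension. Subsections~\ref{sub:telescope} and~\ref{sub:reduce} make these statements precise, and Subsection~\ref{sub:main} assembles the algorithm.

Let $w=\min_i|T_i|$, so that $\mu\ge2^{-w}$. Let $d(i,j)$ be the size of the symmetric difference of the literal sets $T_i$ and $T_j$. Let $\Delta$ be the least power of two that is at least $\max\{128,\,8\log_2(m/\eps)\}$, and put
\[
 J=512\Delta,\qquad R=8\Delta^3,\qquad \theta=m^42^{-\Delta}.
\]
Since $2^{\Delta/2}\ge m^4/\eps$ and $2^{\Delta/2}\ge10^{10}\Delta^2$, we have
\begin{equation}\label{eq:theta}
 \theta\le10^{-10}\,\eps/\Delta^2 .
\end{equation}

\subsection{A Telescoping Decomposition and Its Bias}\label{sub:telescope}

We first link similar terms by locality-sensitive hashing \cite{indyk}, as in the spanners of Har-Peled, Indyk, and Sidiropoulos (2013) \cite{his}. Repeat the following experiment $\Delta$ times. Mark each literal independently with probability $1/(4\Delta)$, and put two terms in the same bucket if they contain the same marked literals. Let $\Gamma$ be the bipartite graph that joins each index $i\in[m]$ to its $\Delta$ buckets, and let $\dist$ denote distance in $\Gamma$.

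We then partition $[m]$ in $J$ independent rounds, using the random shifts of Miller, Peng, and Xu (2013) \cite{mpx}; see also \cite{linial}. In each round, draw independent integers $\sigma_1,\dots,\sigma_m$ with $\Prob(\sigma_i=k)=2^{-k-1}$ for $k\ge0$. The \emph{center} of $j$ is the index $i$ that maximizes $\sigma_i-\dist(i,j)$, with ties going to the least index. Indices with the same center form a \emph{cluster}. An index is \emph{interior} if all indices within distance $4$ of it belong to its cluster.

\begin{lemma}\label{lem:cluster}
With probability at least $0.99$, the graph, the centers, and the interior indices are computed in time $\Ot(L)$, and the following statements hold.
\begin{enumerate}
\item[(a)] If $d(i,j)\le2\Delta$, then $\dist(i,j)\le2$.
\item[(b)] If $i$ is the center of $j$ in some round, then $d(i,j)\le R$.
\item[(c)] Every index is interior in at least one round.
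\end{enumerate}
\end{lemma}

The proof appears in Appendix~\ref{app:cluster}. Let $t(j)$ be the first round in which $j$ is interior. For $t\in[J]$, define
\begin{equation}\label{eq:sets}
 I_t=\{j:t(j)=t\},\qquad
 S_t^+=\{j:t(j)\ge t,\ \dist(j,I_t)\le2\},\qquad
 S_t^-=S_t^+\setminus I_t .
\end{equation}
Put $\nu_t^\pm=\sum_B\mu(S_t^\pm\cap B)$, where $B$ runs over the clusters of round $t$. The difference $\nu_t^+-\nu_t^-$ approximates the mass lost when $I_t$ is deleted from the terms that remain at round $t$. These losses telescope.

\begin{proposition}\label{prop:bias}
If statements (a) and (c) of Lemma~\ref{lem:cluster} hold, then
\[
 \Bigl|\sum_{t=1}^J(\nu_t^+-\nu_t^-)-\mu\Bigr|\le\theta\mu,
 \qquad\text{and}\qquad \nu_t^\pm\le(1+\theta)\mu\quad\text{for all }t.
\]
\end{proposition}

\begin{proof}
If $d(i,j)>2\Delta$, then
\[
 |T_i\cup T_j|=\tfrac12\bigl(|T_i|+|T_j|+d(i,j)\bigr)>w+\Delta,
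\]
so $C_i\cap C_j$ has measure at most $2^{-w-\Delta}\le2^{-\Delta}\mu$. Let $\mathcal E$ be the union of these intersections. Its measure is at most $m^22^{-\Delta}\mu\le\theta\mu/m$.

For an assignment $x$, let $X=\{i:x\in C_i\}$. Let $N_t^\pm(x)$ count the clusters of round $t$ that meet $X\cap S_t^\pm$. Then $\nu_t^\pm$ is the average of $N_t^\pm$ over the cube. For every $x$,
\[
 N_t^\pm(x)\le m,\qquad
 0\le\sum_t\bigl(N_t^+(x)-N_t^-(x)\bigr)\le\sum_t|X\cap I_t|\le m .
\]
Thus $\mathcal E$ contributes at most $\theta\mu$ to either claimed bound. It suffices to show that, for $x\notin\mathcal E$,
\begin{equation}\label{eq:pointwise}
 \sum_t\bigl(N_t^+(x)-N_t^-(x)\bigr)=\mathbf 1\{X\ne\emptyset\},
 \qquad N_t^\pm(x)\le\mathbf 1\{X\ne\emptyset\}.
\end{equation}

For such $x$, any two members of $X$ are within distance $2$ by (a). If $X\cap I_t=\emptyset$, the $t$th summand vanishes. Otherwise, $X$ lies within distance $2$ of a member of $I_t$, and hence in one cluster. In this case,
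\[
 X\cap S_t^+=\{i\in X:t(i)\ge t\},\qquad
 X\cap S_t^-=\{i\in X:t(i)>t\}.
\]
The summand is therefore $1$ if $t=\max_{i\in X}t(i)$ and $0$ otherwise. This proves the identity in \eqref{eq:pointwise}.

Finally, if $X$ meets $S_t^+$, then all of $X$ lies within distance $4$ of one member of $I_t$. So $X$ lies in one cluster, which proves the inequality in \eqref{eq:pointwise}.
\end{proof}

\subsection{Dimension Reduction}\label{sub:reduce}

Fix $w$ variables of the center of a cluster. The terms of the cluster admit few assignments to these variables, so a short linear fingerprint distinguishes them. The other variables can be restricted to a small random affine sample. Both operations turn subcubes into affine subspaces. This gives the next lemma, which is proved in Appendix~\ref{app:reduce}.

\begin{lemma}\label{lem:reduce}
Assume statement (b) of Lemma~\ref{lem:cluster}. Fix a round and a set $S\subseteq[m]$, and let $\nu=\sum_B\mu(S\cap B)$, the sum being over the clusters of that round. Put $q=2(R+\Delta)$ and $D=\lceil\log_2m\rceil+2q$. In time $\Ot(L)$, one can construct random affine subspaces $A_j\subseteq\F^D$, $j\in S$, such that $Y=2^{-w-q}|\bigcup_{j\in S}A_j|$ satisfies
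\[
 \Prob\bigl(|Y-\nu|>a\mu\bigr)\le\theta+\theta/a\qquad\text{for every }a>0 .
\]
\end{lemma}

\subsection{Procedure and Running Time}\label{sub:main}

Algorithm~\ref{alg:main} combines the preceding steps. It returns $0$ if Step 1 exceeds its time bound or leaves an index that is never interior.

\begin{algorithm}
\caption{Approximate DNF counting}\label{alg:main}
\begin{algorithmic}[1]
\State Construct $\Gamma$ and the $J$ partitions of Subsection~\ref{sub:telescope}.
\State Set $a\gets\eps/(16J)$.
\For{$t=1,\dots,J$ and each sign $\pm$}
 \State Form $S_t^\pm$ by \eqref{eq:sets}, and apply Lemma~\ref{lem:reduce} to it with the clusters of round $t$.
 \State Run the algorithm of Theorem~\ref{thm:affine} on these subspaces $\Theta(\log J)$ times, with accuracy $a$.
 \State Set $\widehat Y_t^\pm$ to $2^{-w-q}$ times the median answer.
\EndFor
\State \Return $\widehat\mu=\sum_{t=1}^J(\widehat Y_t^+-\widehat Y_t^-)$.
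\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every DNF formula with $m$ terms and length $L$, and every $0<\eps\le1/2$, Algorithm~\ref{alg:main} runs in time
\[
 \Ot\bigl(L+m/\eps+1/\eps^2\bigr)
\]
and satisfies $|\widehat\mu-\mu|\le\eps\mu$ with probability at least $9/10$.
\end{theorem}

The proof appears in Appendix~\ref{app:main}. The median of $O(\log(1/\delta))$ runs fails with probability at most $\delta$. As an example, let the terms have polylogarithmic width and let $\eps=1/m$. The Karp--Luby--Madras bound is then cubic in $m$, while Theorem~\ref{thm:main} gives $\Ot(m^2)$. There is no conflict with the lower bound in \cite{blnrw}, since the algorithm uses the equations that define the terms.

\section{Arbitrary Product Distributions}\label{sec:weighted}

Now let the variables be independent with given probabilities in $(0,1)$, each a binary fraction that fits in a word. Write $\pi$ for their joint law and $\pi(F)$ for the probability that $F$ is satisfied. We replace affine samples by Cartesian products of samples, on which $F$ can be evaluated by matrix multiplication. Subsection~\ref{sub:multi} constructs the estimator, and Subsection~\ref{sub:wcost} gives its cost.

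\subsection{A Recursive Multilevel Estimator}\label{sub:multi}

An average over a product of two samples of size $M$, as studied in \cite{kuntz}, uses $M^2$ points but can have variance of order $1/M$. We cancel the excess by adding coupled differences between levels, as in multilevel and multi-index Monte Carlo \cite{giles,hajiali,heinrich}. One step of the construction is Smolyak's formula \cite{smolyak}, whose randomized form is analyzed in \cite{gnewuch}. We apply it recursively until every factor is small.

Add unused variables so that $n\ge2$ is a power of two, and place the variables at the leaves of a complete binary tree. For each node $v$, let $\pi_v$ be the law of the variables below $v$. Draw a sequence of independent samples from $\pi_v$, independently for different nodes.

Fix integers $\kappa\ge5$ and $s\ge1$, and let $\Lambda=\kappa s$. We define signed measures $Q_{v,\ell}$ for $0\le\ell\le\Lambda$. If $\ell<s$, let $Q_{v,\ell}$ be the empirical measure of the first $2^\ell$ samples at $v$. If $\ell\ge s$ and $v$ is a leaf, let $Q_{v,\ell}=\pi_v$. If $\ell\ge s$ and $v$ has children $u$ and $u'$, let
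\begin{equation}\label{eq:smolyak}
 Q_{v,\ell}=\sum_{i+j=\ell}Q_{u,i}\otimes Q_{u',j}
 -\sum_{i+j=\ell-1}Q_{u,i}\otimes Q_{u',j}.
\end{equation}
The same realizations are used in both sums. Write $Q$ for the measure at the root and level $\Lambda$. The next lemma is proved in Appendix~\ref{app:multi}.

\begin{lemma}\label{lem:multi}
Let $\beta=2^s(12\kappa+5)^{\kappa\log_2n}(\Lambda+1)^{\kappa-1}$. For every $f:\{0,1\}^n\to[-1,1]$,
\[
 \E\bigl(Q(f)-\pi(f)\bigr)^2\le\beta^2\,2^{-\Lambda}.
\]
Moreover, expanding \eqref{eq:smolyak} writes $Q$ as a signed sum of at most $\beta$ product measures. In each of them, every factor is a weighted list of at most $2^s$ points, and the product of the list lengths is at most $2^\Lambda$.
\end{lemma}

\subsection{Computational Complexity}\label{sub:wcost}

Let $\tau\in(2,3]$ be such that the integer product of two $M\times M$ zero--one matrices can be computed in time $O(M^\tau)$. By \cite{cw}, one may take $\tau=2.38$.

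\begin{theorem}\label{thm:weighted}
For every fixed $\eta>0$, there are a constant $c$ and a randomized algorithm that estimates $\pi(F)$ to additive error $\eps$, with probability at least $3/4$, in time
\[
 \Ot\Bigl(n^c\eps^{-\eta}\bigl(m\,\eps^{1-\tau}+m^{\tau-2}\eps^{-2}\bigr)\Bigr).
\]
\end{theorem}

The proof appears in Appendix~\ref{app:weighted}. If $m$ and $1/\eps$ are polynomially related and $n=m^{o(1)}$, then a small enough $\eta$ makes this bound polynomially smaller than $m/\eps^2$. Unlike Theorem~\ref{thm:main}, this theorem controls only the additive error.

\section{Conclusion}\label{sec:conclusion}

The Karp--Luby--Madras bound is optimal for unions of black-box sets, but it is not optimal for DNF counting. Evaluating a structured sample in bulk gives the running time $\Ot(L+m/\eps+1/\eps^2)$ for every formula.

We have not shown that this time is optimal. In particular, we do not know whether the term $m/\eps$ can be removed. We also do not know whether the same bound holds for relative error under arbitrary product distributions, or for unions of boxes in unbounded dimension. The constants and logarithmic factors in Section~\ref{sec:dnf} are large, and we make no claim about practical performance.

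\appendix

\section{Proofs for Section~\ref{sec:affine}}

\subsection{Proof of Lemma~\ref{lem:recover}}\label{app:recover}

\begin{proof}
Call a cell $(g,y)$ \emph{pure} if $f_{g,0}(y)>0$ and $f_{g,j}(y)\in\{0,f_{g,0}(y)\}$ for every $j\in[D]$. Because $c$ is nonnegative, this says that the cell contains a support point and that all its support points agree in every coordinate. Thus a cell is pure exactly when it contains one support point $x$. The tables then reveal $x$ and the value $c(x)=f_{g,0}(y)$.

Collect the points of all pure cells and remove duplicates by sorting. If their values sum to the total mass $\sum_yf_{1,0}(y)$, return their number. Otherwise, report failure. By nonnegativity, the test passes exactly when every support point has been found. There are $\rho2^r=O(K\log K)$ cells, which gives the time bound.

Suppose that $|\spt c|\le K$. Two distinct points collide under $G_g$ with probability $2^{-r}$. Hence a given support point is alone in its cell with probability at least $1-K2^{-r}\ge1/2$. Some support point is missed by all $\rho$ matrices with probability at most $K2^{-\rho}\le1/10$.
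\end{proof}

\subsection{Proof of Theorem~\ref{thm:affine}}\label{app:affine}

\begin{proof}
Choose the matrices $G_g$ independently of $(H,b)$. There are $\rho(D+1)^2$ tables, each with $2^r=O(1/\eps^2)$ cells.

Consider the insertion of $A$ and the table indexed by $(\ell,g,j)$. Let $A'=A\cap W_\ell$ if $j=0$, and let $A'=A\cap W_\ell\cap\{x:x_j=1\}$ otherwise. If $A'$ is empty, the table does not change. If it is not, all nonempty fibers of $G_g$ on $A'$ have the same size, and the table increases by
\[
 2^{\dim A'-\dim G_gA'}\,\mathbf 1_{G_gA'} .
\]
Gaussian elimination finds $A'$ and $G_gA'$. Proposition~\ref{prop:arrays} then performs the update by changing $O(1/\eps)$ entries, each by at most $2^D$ in absolute value. These changes do not depend on how $A$ is described, so a deletion can cancel them exactly. All entries therefore have $O(D+\log m)$ bits. This proves the bounds on update time and space.

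A query evaluates all tables by Proposition~\ref{prop:arrays} and applies Lemma~\ref{lem:recover} at every level. This takes time $\Pi/\eps^2$. With probability at least $4/5$, the event of Proposition~\ref{prop:variance} holds and recovery succeeds at level $\ell^*$. The least successful level $\ell$ is then at most $\ell^*$. Its count $Z_\ell$ is exact, so the answer has relative error at most $\eps$.
\end{proof}

\section{Proofs for Section~\ref{sec:dnf}}

\subsection{Proof of Lemma~\ref{lem:cluster}}\label{app:cluster}

\begin{proof}
In one repetition, $i$ and $j$ share a bucket with probability $(1-1/(4\Delta))^{d(i,j)}$. This is at least $1/2$ if $d(i,j)\le2\Delta$. Hence (a) fails with probability at most $m^22^{-\Delta}$.

The probability that some pair with $d(i,j)>8\Delta^2$ shares a bucket is at most $m^2\Delta e^{-2\Delta}$. The probability that some shift exceeds $2\Delta$ is at most $mJ2^{-2\Delta}$. Suppose that neither event occurs. If $i$ is the center of $j$, then
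\[
 \sigma_i-\dist(i,j)\ge\sigma_j\ge0 .
\]
So $i$ and $j$ are joined by a path through at most $\Delta$ buckets. The triangle inequality gives $d(i,j)\le8\Delta^3$, which is (b).

For (c), fix $\Gamma$, a round, and an index $j$. Map each shift vector to the vector obtained by adding $9$ to the shift of the center $i$ of $j$. Under the new vector, the score of $i$ at $j$ exceeds every other score by at least $9$. Moving a distance of at most $4$ changes each finite score by at most $4$, so $j$ is now interior. The map is injective, because $i$ remains the center of $j$. It multiplies the probability of each vector by $2^{-9}$. Thus $j$ is interior with probability at least $2^{-9}$, and (c) fails with probability at most $m(1-2^{-9})^J\le me^{-\Delta}$. By \eqref{eq:theta}, the four failure probabilities sum to less than $0.01$.

The buckets are found by sorting lists of total length at most $\Delta L$, and $\Gamma$ has $m\Delta$ edges. We stop if a shift exceeds $2\Delta$. In each round, the centers are found by one run of Dijkstra's algorithm, started from all $i\in[m]$ with the lexicographic keys $(-\sigma_i,i)$. Four passes over the edges give the least and greatest center label within distance $4$ of each index. The index is interior exactly when these labels agree. The total time is $\Ot(L)$.
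\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduce}}\label{app:reduce}

\begin{proof}
For a cluster $B$ with center $i$, let $V_B$ consist of the first $w$ variables of $T_i$, and put $m_B=|S\cap B|$. For $j\in S\cap B$, write $C_j=C_j'\times C_j''$, where the first factor concerns the variables in $V_B$. Each variable of $V_B$ that is absent from $T_j$ contributes a literal to $T_i\setminus T_j$. Hence $|C_j'|\le2^R$ by (b).

For each variable $v$, draw $\phi_v,\psi_v\in\F^q$ and $\zeta_v\in\F$ uniformly and independently. For $y\in\F^{V_B}$ and $u\in\F^q$, set
\[
 \Phi_B(y)=\sum_{v\in V_B}y_v\phi_v,\qquad
 z_B(u)=(\psi_v\cdot u+\zeta_v)_{v\notin V_B}.
\]
Let $\langle i\rangle$ be the binary expansion of $i-1$ with $\lceil\log_2m\rceil$ digits, and define
\[
 A_j=\{\langle i\rangle\}\times\Phi_B(C_j')\times\{u\in\F^q:z_B(u)\in C_j''\}.
\]
The second factor is given by a point and at most $R$ spanning vectors. The third is given by at most $|T_j|$ equations in $q$ unknowns. Since $w\le|T_j|$ and $q=O(\Delta^3)$, Gaussian elimination produces $A_j$ in time $\Ot(|T_j|)$.

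The set $\bigcup_{j\in S\cap B}C_j'$ has at most $m_B2^R$ points. Each $\Phi_B$ is injective on its set, except on an event of total probability at most
\[
 \sum_Bm_B^2\,2^{2R-q}\le m^22^{-2\Delta}\le\theta .
\]
Let $g_B(z)$ be the number of $y$ with $(y,z)\in\bigcup_{j\in S\cap B}C_j$. Subspaces from different clusters are disjoint because their first factors differ. When all the maps are injective, $Y$ therefore equals
\[
 Y'=2^{-w}\sum_B2^{-q}\sum_{u\in\F^q}g_B(z_B(u)).
\]

We have $0\le g_B\le m_B2^R$, and the uniform average of $g_B$ is $2^w\mu(S\cap B)$. For fixed $B$, the points $z_B(u)$ are uniform and pairwise independent. The average over $u$ thus has standard deviation at most $m_B2^{R-q/2}=m_B2^{-\Delta}$. Consequently,
\[
 \E|Y'-\nu|\le2^{-w}m2^{-\Delta}\le\theta\mu .
\]
Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:main}

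\begin{proof}
Condition on partitions that satisfy Lemma~\ref{lem:cluster}. Let $Y_t^\pm$ be the quantity $Y$ of Lemma~\ref{lem:reduce} for the set $S_t^\pm$. By \eqref{eq:theta} and $a=\eps/(16J)$, we have $2J(\theta+\theta/a)<0.01$. So, with probability at least $0.99$, all $t$ and both signs satisfy
\[
 |Y_t^\pm-\nu_t^\pm|\le a\mu .
\]
Proposition~\ref{prop:bias} then gives $Y_t^\pm\le2\mu$.

By Theorem~\ref{thm:affine} and a Chernoff bound, the number of runs in Step 5 can be chosen so that each median fails with probability at most $1/(200J)$. With probability at least $0.99$, all medians then satisfy $|\widehat Y_t^\pm-Y_t^\pm|\le aY_t^\pm\le2a\mu$. Altogether, with probability at least $0.97$, Proposition~\ref{prop:bias} yields
\[
 |\widehat\mu-\mu|\le\theta\mu+2J\cdot3a\mu
 =\Bigl(\theta+\frac{3\eps}{8}\Bigr)\mu\le\eps\mu .
\]

Step 1 and each execution of Step 4 take time $\Ot(L)$. There are $O(J\log J)$ calls to the algorithm of Theorem~\ref{thm:affine}. Each has at most $m$ subspaces, dimension $O(\Delta^3)$, and accuracy $\eps/(16J)$. Since $\Delta$ and $J$ are $O(\log(L/\eps))$, the total time is $\Ot(L+m/\eps+1/\eps^2)$.
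\end{proof}

\section{Proofs for Section~\ref{sec:weighted}}

\subsection{Proof of Lemma~\ref{lem:multi}}\label{app:multi}

\begin{proof}
For a random signed measure $E$ on the variables below $v$, let $\|E\|^2$ be the supremum of $\E[E(f)^2]$ over the unit ball of $L^2(\pi_v)$. Then $\|\cdot\|$ satisfies the triangle inequality, and $\|\pi_v\|=1$. If $E(f)=\langle e,f\rangle$, then $\|E\|^2$ is the norm of the operator $f\mapsto\E[\langle e,f\rangle e]$. For independent $E$ and $E'$, the operator of $E\otimes E'$ is the tensor product of their operators. Hence $\|E\otimes E'\|=\|E\|\,\|E'\|$.

Put $E_{v,\ell}=Q_{v,\ell}-\pi_v$. If $\ell<s$ or $v$ is a leaf, then $\|E_{v,\ell}\|\le2^{-\ell/2}$. Otherwise, the terms of \eqref{eq:smolyak} that contain only one error factor telescope, leaving
\begin{equation}\label{eq:errors}
 E_{v,\ell}=E_{u,\ell}\otimes\pi_{u'}+\pi_u\otimes E_{u',\ell}
 +\sum_{i+j=\ell}E_{u,i}\otimes E_{u',j}
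 -\sum_{i+j=\ell-1}E_{u,i}\otimes E_{u',j}.
\end{equation}
Define $\beta_h(\ell)=1$ if $h=0$ or $\ell<s$. In all other cases, define
\[
 \beta_h(\ell)=2\beta_{h-1}(\ell)+\Sigma_h(\ell)+2\Sigma_h(\ell-1),
 \qquad
 \Sigma_h(\ell)=\sum_{i+j=\ell}\beta_{h-1}(i)\beta_{h-1}(j).
\]
The two subtrees use independent samples. Induction on the height $h$ of $v$, using \eqref{eq:errors}, therefore gives $\|E_{v,\ell}\|\le2^{-\ell/2}\beta_h(\ell)$. The same induction applied to \eqref{eq:smolyak} expands $Q_{v,\ell}$ into at most $\beta_h(\ell)$ signed product measures. Their factors have at most $2^s$ points each, and their list lengths have product at most $2^\ell$.

Let $C=12\kappa+5$. It remains to prove that
\begin{equation}\label{eq:beta}
 \beta_h(\ell)\le2^{\ell/\kappa}C^{hk}(\Lambda+1)^{k-1},
 \qquad s\le\ell\le\Lambda,\quad k=\lfloor\ell/s\rfloor .
\end{equation}
This is clear for $h=0$. For $h\ge1$, put $b=2^{\ell/\kappa}C^{(h-1)k}(\Lambda+1)^{k-1}$. The induction hypothesis gives $\beta_{h-1}(j)\le2^{-(\ell-j)/\kappa}b$ for $s\le j\le\ell$. The same bound holds for $j<s$, where the left side equals $1$.

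Consider either $\Sigma_h(\ell)$ or $\Sigma_h(\ell-1)$. The terms with $i<s$ sum to at most $b/(1-2^{-1/\kappa})\le2\kappa b$, and so do the terms with $j<s$. Each term with $i,j\ge s$ is at most $b/(\Lambda+1)$, because $\lfloor i/s\rfloor+\lfloor j/s\rfloor\le k$. There are at most $\Lambda+1$ such terms. It follows that
\[
 \beta_h(\ell)\le2b+3(4\kappa+1)b=Cb\le C^kb,
\]
which proves \eqref{eq:beta}. Taking $h=\log_2n$ and $\ell=\Lambda$ gives the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:weighted}}\label{app:weighted}

\begin{proof}
All constants in this proof may depend on $\kappa$. Choose the least $s\ge1$ for which $\beta2^{-\Lambda/2}\le\eps/2$. Since $(\kappa s+1)^{\kappa-1}=O(2^s)$, we have $\beta\le n^{O(1)}2^{2s}$. Hence such an $s$ exists, and
\begin{equation}\label{eq:s}
 2^s\le n^{O(1)}\eps^{-2/(\kappa-4)} .
\end{equation}
The algorithm returns $Q(F)$. By Lemma~\ref{lem:multi} and Markov's inequality, its error exceeds $\eps$ with probability at most $1/4$.

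Consider one product measure in the expansion of $Q$. Divide its factors into two groups, always assigning the next factor to the group whose list lengths have the smaller product. The ratio of the two products never exceeds $2^s$. Each group therefore generates a list of at most $M=2^{(\Lambda+s)/2}$ partial assignments.

For each group, form the zero--one matrix whose entry $(y,i)$ indicates that the partial assignment $y$ falsifies no literal of $T_i$. Call the two matrices $X$ and $X'$. They are built in time $O(nmM)$. The entry $(y,y')$ of $X(X')^{\mathsf T}$ counts the terms satisfied by $(y,y')$. Adding the weights of the positive entries gives the probability of $F$ under this product measure. Splitting the matrices into square blocks of side about $\min\{m,M\}$ computes their product in time
\[
 O\bigl(mM^{\tau-1}+m^{\tau-2}M^2\bigr).
\]

By \eqref{eq:s}, we have $M\le n^{O(1)}\eps^{-(\kappa+1)/(\kappa-4)}$, and the number of product measures is at most $n^{O(1)}\eps^{-4/(\kappa-4)}$. As $\kappa$ grows, these exponents of $1/\eps$ tend to $1$ and $0$, respectively. A sufficiently large $\kappa=\kappa(\eta)$ gives the stated running time.
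\end{proof}

\end{document}
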